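\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cost}{\mathsf c}
\newcommand{\gep}{\varepsilon}
\newcommand{\gs}{\sigma}
\newcommand{\gL}{\Lambda}
\newcommand{\go}{\omega}

\begin{document}

\title[The kinetic Ising model in a pure phase]{Quasi-polynomial Relaxation of the Kinetic Ising Model in a Pure Phase, in Every Dimension and up to the Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Glauber dynamics of the nearest neighbor Ising model on $\Z^d$, $d\ge3$, at zero field and at an arbitrary inverse temperature $\beta>\beta_c$. We prove that, in any subset of a cube of side $N$ with plus boundary conditions, the mixing time, the inverse spectral gap and the logarithmic Sobolev constant are at most $\exp(C(\log N)^5)$. It follows that the time auto-correlation of a spin in the infinite volume plus phase is at most $C\exp(-e^{c(\log t)^{1/5}})$. The main step shows that, at every positive temperature, an interface on a helical cylinder is not pinned by the lattice. This is a thermal counterpart of a basic fact of Aubry--Mather theory, and its proof needs no information on the shape or on the fluctuations of the interface.
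\end{abstract}

\maketitle

\section{Introduction}

At high temperature the Glauber dynamics of the Ising model in a cube of side $N$ reaches equilibrium in a time of order $\log N$. At low temperature and with free boundary conditions this time is exponential in $N^{d-1}$, because the system must build an interface in order to go from one phase to the other. Both regimes are described in \cite{M2}.

This paper is about plus boundary conditions below the critical temperature. The slow step is then the disappearance of a droplet of the minus phase, which should shrink by mean curvature in a time of order $N^2$ (Lifshitz \cite{Li}). Bodineau and Martinelli \cite{BM} proved that the logarithmic Sobolev constant is at least $N^2$, up to logarithms, in every dimension. They supported the sharpness of this bound with a toy model and left upper bounds as an open problem. The same droplets govern the relaxation of the infinite volume plus phase, which according to Huse and Fisher \cite{HF} is stretched exponential for $d=2$ and exponential for $d\ge3$.

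In two dimensions the upper bound was lowered successively by Martinelli \cite{M1} and by Martinelli and Toninelli \cite{MT}. Lubetzky, Martinelli, Sly and Toninelli \cite{LMST} reached a quasi-polynomial bound for all $\beta>\beta_c$, and Ganguly and Gheissari \cite{GG} recently reached a polynomial one. These works use that a planar interface resembles a random walk. For $d\ge3$ the Lifshitz law is known up to logarithms at zero temperature \cite{CMST,La}. At positive temperature the published bounds that we know of are exponential in a power of $N$: the general estimate $\exp(CN^{d-1})$, and Sugimine's improvement of it for large $\beta$ \cite{S}.

We prove a quasi-polynomial bound for every $d\ge3$ and every $\beta>\beta_c$. We do not obtain a polynomial bound, and in particular we do not reach the Lifshitz law.

The difficulty is to exclude that the lattice pins the interface, at temperatures where almost nothing is known about the latter. We wrap $\Z^d$ on a helical cylinder, which has a symmetry that advances the interface by a volume of exactly one site. At zero temperature such a symmetry excludes large barriers by the classical argument of Aubry--Mather theory (see \cite{Ba,CL}): a ground state can be chosen ordered with its translates, and two consecutive translates then differ by one spin. At positive temperature they differ by one spin only on average, which leaves room for rare and large avalanches. We generate many configurations from a common noise and show that every large avalanche can be cut in two by a configuration which is not too unlikely. If this failed, we could select an unbreakable avalanche that depends continuously on the noise, and its translates would not fit in one site per period.

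Several ingredients have a history. The submodularity of entropy under the sequential monotone coupling is the basis of the transport proof of the four functions theorem by Gozlan, Roberto, Samson and Tetali \cite{GRST}. Our way of changing the noise follows Marton's coupling \cite{Ma}. Unbreakable avalanches are analogous to the tangles of Robertson and Seymour \cite{RS}. Chaining weak Poincar\'e inequalities along domains which differ by one site is done in \cite{EEGP,GG}. The new part of the argument is Section~\ref{sec:rigid}.

\section{The model and the Main Results}

Throughout, $c,C$ are positive constants which depend only on $d$ and $\beta$ and may change from line to line.

\subsection{The Ising model}
Let $B_N=[-N,N]^d\cap\Z^d$. For a finite $\gL\subset\Z^d$, the Gibbs measure $\mu^+_\gL$ on $\{\pm1\}^\gL$ is proportional to $\exp(\beta\sum\gs_x\gs_y)$, where the sum is over the edges $xy$ meeting $\gL$ and $\gs\equiv+1$ outside $\gL$. The plus phase $\mu^+$ is the limit as $\gL\uparrow\Z^d$. The magnetization $m^*=\mu^+(\gs_0)$ is positive for $\beta>\beta_c$. Given all the other spins, a spin takes each value with probability at least $\kappa=(1+e^{4d\beta})^{-1}$.

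For an integer $R\ge2$, the \emph{helical cylinder} is the graph on $\Z$ in which $i$ and $j$ are neighbors when $|i-j|\in\{1,R,\dots,R^{d-1}\}$. It is covered by $\Z^d$ through
\[
\varphi(x)=x_1+Rx_2+\dots+R^{d-1}x_d ,
\]
and $\varphi$ is injective on every cube with at most $R$ sites per side. We identify a configuration on the cylinder with its set $X$ of plus sites, and write $e(X)$ for the number of edges between $X$ and its complement. Fix a length $n$. For $s\in\Z$ let
\[
W_s=\{s+1,\dots,s+n\},\qquad \Omega_s=\{X:\ (-\infty,s]\subset X\subset(-\infty,s+n]\},
\]
\begin{equation}\label{eq:pi}
\pi_s(X)=Z^{-1}e^{-2\beta e(X)},\qquad X\in\Omega_s .
\end{equation}
This is the Ising measure in the window $W_s$ with plus spins on the left and minus spins on the right. The constant $Z$ does not depend on $s$. For $A\subset\Omega_s$, let $\partial A$ be the set of $X\in A$ which differ at exactly one site from an element of $\Omega_s\setminus A$.

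\subsection{The Glauber dynamics}
We use the heat bath dynamics, in which each spin is resampled at rate one from its conditional law. Its semigroup is denoted by $P^\gL_t$ for $\mu_\gL^+$, by $P_t^s$ for $\pi_s$, and by $P_t$ on $\Z^d$. It is monotone in the initial configuration and in the boundary conditions. The Dirichlet form $\cE_\gL(f,f)$ is comparable to $\sum_x\mu^+_\gL(|\nabla_xf|^2)$, where $\nabla_xf$ is the change of $f$ when the spin at $x$ is flipped.

The inverse spectral gap $S_\gL$ and the logarithmic Sobolev constant $L_\gL$ are the best constants in
\[
\operatorname{Var}_{\mu^+_\gL}(f)\le S_\gL\,\cE_\gL(f,f),\qquad
\operatorname{Ent}_{\mu^+_\gL}(f^2)\le L_\gL\,\cE_\gL(f,f).
\]
The mixing time $t^{\rm mix}_\gL$ is the first time at which, from every initial configuration, the law of the process is within $1/4$ of $\mu^+_\gL$ in total variation.

\subsection{Main Results}

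\begin{thm}\label{thm:mix}
Let $d\ge3$ and $\beta>\beta_c$. For all $N\ge2$ and all $\gL\subset B_N$,
\[
\max\{t^{\rm mix}_\gL,\,S_\gL,\,L_\gL\}\le\exp\big(C(\log N)^5\big).
\]
\end{thm}

By comparison of Dirichlet forms the same holds for all reversible flip rates bounded away from $0$ and $\infty$, such as those of \cite{BM}. The next result concerns the infinite volume dynamics.

\begin{thm}\label{thm:auto}
Let $d\ge3$ and $\beta>\beta_c$. For all $t\ge1$,
\[
\mu^+\big((P_t\gs_0-m^*)^2\big)\le4\big(P_t\gs_0(+)-m^*\big)\le C\exp\big(-e^{c(\log t)^{1/5}}\big).
\]
\end{thm}

Both theorems rest on the absence of bottlenecks for the helical interface. This holds at every temperature and uniformly in the width of the cylinder.

\begin{thm}\label{thm:cyl}
For all $d\ge2$ and $0\le\beta<\infty$ there is $n_0$ such that, for all $n\ge n_0$, $R\ge2$, $s\in\Z$ and $A\subset\Omega_s$ with $n^{-10}\le\pi_s(A)\le1-n^{-10}$,
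\[
\pi_s(\partial A)\ge\exp\big(-(\log n)^5\big).
\]
\end{thm}

\section{Equilibrium Estimates}\label{sec:eq}

In this section $d\ge3$ and $\beta>\beta_c$. Let $\phi$ be the FK--Ising measure on $\Z^d$ with parameter $p=1-e^{-2\beta}$, and let $\phi^0_B,\phi^1_B$ be the free and wired measures in a cube $B$. We use three known facts.
\begin{enumerate}[(E1)]
\item \cite[Theorem 1.1]{DGR}. The covariances satisfy $0\le\mu^+(\gs_x;\gs_y)\le e^{-c|x-y|}$.
\item \cite[Proposition 1.5]{DGR}. For every edge $e$ of $B_N$,
\[
\phi^1_{B_{4N}}(e\text{ open})-\phi^0_{B_{4N}}(e\text{ open})\le\exp\big(-c(\log N)^{1+c}\big).
\]
\item \cite{P,B}, see \cite[(3.1)]{DGR}. With $\phi$-probability at least $1-e^{-cN}$, the configuration in $B_N$ has a cluster which touches all faces and contains every open path of diameter $N$ in $B_N$.
\end{enumerate}

\begin{lem}\label{lem:wsm}
Let $x\in U\subset V$, with $U$ finite and $V$ finite or equal to $\Z^d$. Then
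\[
0\le\mu_U^+(\gs_x)-\mu_V^+(\gs_x)\le Ce^{-c\operatorname{dist}(x,V\setminus U)}.
\]
\end{lem}

\begin{proof}
Removing a site $y$ from a finite domain $D$ increases the mean of $\gs_x$ by $\mu^+_D(\gs_x;\gs_y)/(1+\mu_D^+(\gs_y))$. By the GHS inequality this is at most $\mu^+(\gs_x;\gs_y)$. Sum over $y\in V\setminus U$ and use (E1).
\end{proof}

The next lemma finds the plus phase inside the cylinder.

\begin{lem}\label{lem:overlap}
Let $R=40N$ and $n=R^{2d}$. There is $s^*$ such that $\varphi(B_N)\subset W_{s^*}$ and, as $N\to\infty$, the law of $(\gs_{\varphi(x)})_{x\in B_N}$ under $\pi_{s^*}$ is within $\frac12+o(1)$ of the marginal of $\mu^+$ in total variation.
\end{lem}

\begin{proof}
Let $\phi^{\rm w}$ be the FK measure on the edges meeting $W_0$, with all outside sites wired together. The Edwards--Sokal coupling produces $\pi_0$ from the measure $\phi^\pm$ obtained by conditioning $\phi^{\rm w}$ on the absence of an open path between the two sides. It suffices for this to close at most $2R^{d-1}$ edges, so the relative entropy of $\phi^\pm$ with respect to $\phi^{\rm w}$ is at most $CR^{d-1}$.

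The window contains $R^d$ disjoint translates of $\varphi(B_{16N})$, each isomorphic to $B_{16N}$. Let $\xi_k$ be the edge configuration in the $k$-th translate of $\varphi(B_{4N})$. Under $\phi^{\rm w}$, the law of $\xi_k$ given $\xi_1,\dots,\xi_{k-1}$ lies between the marginals of $\phi^0_{B_{16N}}$ and $\phi^1_{B_{16N}}$. By (E2) it is within $o(1)$ of the marginal of $\phi$. The chain rule for relative entropy and Pinsker's inequality then give a $k$ such that the law of $\xi_k$ under $\phi^\pm$ is within $CR^{-1/2}+o(1)$ of the marginal of $\phi$.

Apply (E3) to the cubes $x+B_N$, $x\in B_N$. It shows that, with $\phi$-probability $1-o(1)$, at most one cluster of the configuration in $B_{4N}$ joins $B_N$ to $\partial B_{4N}$. With probability $1-o(1)$ there is one, since $\phi$ percolates. On this event the spins in $B_N$ are obtained, up to a global flip, by coloring that cluster plus and the others independently. Thus the law $\nu$ under $\pi_0$ of the spins in the $k$-th translate of $\varphi(B_N)$, and its image $\bar\nu$ under the flip, satisfy $\nu+\bar\nu\ge\mu^+$ up to a total mass $o(1)$. One of $\nu,\bar\nu$ is therefore within $\frac12+o(1)$ of $\mu^+$.

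If it is $\bar\nu$, use the mirror image of the translate instead: the map $\gs_i\mapsto-\gs_{n+1-i}$ preserves $\pi_0$, and $x\mapsto-x$ preserves $\mu^+$. Finally shift the center of the chosen translate to the origin.
\end{proof}

\section{The samplers}\label{sec:samp}

In this section and the next one, $\beta$ and $R$ are arbitrary and $n$ is large. The \emph{noise} is a sequence $\go=(\go_i)_{i\in\Z}$ of independent uniform variables in $(0,1)$, with law $\PP$.

\begin{definition}
A \emph{sampler} consists of a deterministic index $s\in\Z$ and of thresholds $p_i\in[0,1]$, where $p_i$ is a measurable function of $(\go_k)_{k<i}$, $p_i=1$ for $i\le s$ and $p_i=0$ for $i>s+n$. Its output is $X=\{i:\go_i\le p_i\}\in\Omega_s$.
\end{definition}

We use the same letter for a sampler and its output. The join $X\vee Y$ and the meet $X\wedge Y$ are defined by taking the maximum, respectively the minimum, of the indices and of the thresholds. Their outputs are $X\cup Y$ and $X\cap Y$, and samplers form a distributive lattice.

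\subsection{The cost of a sampler}
For $i\in W_s$, let $g_i\in[\kappa,1-\kappa]$ be the $\pi_s$-probability that $i$ is plus, given that the configuration agrees with $X$ to the left of $i$. The \emph{exact} sampler $p_i=g_i$ has law $\pi_s$. The \emph{deviation} and the \emph{cost} of a general sampler are the random variables
\[
\|X\|=\Big(\sum_{i\in W_s}(p_i-g_i)^2\Big)^{1/2},\qquad
\cost(X)=\sum_{i\in W_s\cap X}\log\frac{p_i}{g_i}+\sum_{i\in W_s\setminus X}\log\frac{1-p_i}{1-g_i}.
\]

\begin{lem}\label{lem:cost}
Let $X,Y$ be samplers, let $s$ be the index of $X$ and let $C_0=1/(\kappa(1-\kappa))$.
\begin{enumerate}[\rm(a)]
\item $\cost(X\vee Y)+\cost(X\wedge Y)\le\cost(X)+\cost(Y)$.
\item $\EE[e^{-\cost(X)};X\in A]\le\pi_s(A)$ for all $A\subset\Omega_s$.
\item $\EE e^{\cost(X)-C_0\|X\|^2}\le1$ and $2\EE\|X\|^2\le\EE\cost(X)\le C_0\EE\|X\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
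Put $\chi(t,p)=p$ if $t\le p$ and $\chi(t,p)=1-p$ otherwise. By \eqref{eq:pi},
\[
\cost(X)=\log Z+2\beta e(X)+\sum_{i\in\Z}\log\chi(\go_i,p_i).
\]
The sums over $i$ contribute equally to both sides of (a), and $e(X\cup Y)+e(X\cap Y)\le e(X)+e(Y)$. This proves (a). For a fixed $x\in\Omega_s$, successive conditioning gives $\EE[1_{X=x}\prod_i\chi(\go_i,p_i)^{-1}]\le1$, which proves (b).

Given the past, the exponential of the $i$-th term of $\cost(X)$ has mean $1+(p_i-g_i)^2/(g_i(1-g_i))$. This gives the first bound of (c), and the last one by Jensen's inequality. The middle one is Pinsker's inequality for each term.
\end{proof}

\subsection{Steering the noise}
Let $I\subset\Z$ be a finite interval and let $Q$ be a law on $(0,1)^I$ with density at most $K$. Write $F_i(\,\cdot\mid\go'_{<i})$ for the conditional distribution function of the $i$-th coordinate under $Q$. The \emph{Knothe map} $T$ of $Q$ sends $\go$ to the sequence $\go'$ defined recursively by $\go'_i=F_i^{-1}(\go_i\mid\go'_{<i})$ for $i\in I$, and by $\go_i'=\go_i$ otherwise. The law of $(\go'_i)_{i\in I}$ is $Q$. The \emph{displacement} $\Delta(\go)$ is defined by
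\[
\Delta^2=\sum_{i\in I}\Delta_i^2,\qquad\Delta_i=\sup_t|F_i(t\mid\go'_{<i})-t| .
\]
When $Q$ is uniform on a set $A$ of Lebesgue measure $|A|>0$, we write $T_A$ and $\Delta_A$.

\begin{lem}\label{lem:steer}
We have $\EE e^{\Delta^2/2}\le\sqrt K$. Moreover, for every sampler $X$ there are samplers $X',X''$ with the same index such that, almost surely,
\begin{align*}
X'(T\go)&=X(\go),&\|X'\|(T\go)&\le\|X\|(\go)+\Delta(\go),\\
X''(\go)&=X(T\go),&\|X''\|(\go)&\le\|X\|(T\go)+\Delta(\go).
\end{align*}
\end{lem}

\begin{proof}
Let $f_i$ be the conditional densities and $a_i=\int\sqrt{f_i}$. Under $Q$ the product $\prod_if_i^{-1/2}a_i^{-1}$ has mean one, while $\prod_if_i\le K$. Bounding total variation by the Hellinger affinity gives $\Delta_i^2\le1-a_i^2\le-2\log a_i$. The first claim follows.

Since $F_i$ is continuous, $\go_{<i}$ and $\go'_{<i}$ determine each other. Also $\go_i\le p$ is equivalent to $\go'_i\le F_i^{-1}(p)$, and $\go_i'\le p$ is equivalent to $\go_i\le F_i(p)$. So we obtain $X'$ and $X''$ by applying $F_i^{-1}$, respectively $F_i$, to the thresholds in the window. This moves the $i$-th threshold by at most $\Delta_i$.
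\end{proof}

\section{Rigid weights}\label{sec:rigid}

A \emph{weight} is a probability measure on $W_n=\{n+1,\dots,2n\}$ which gives mass at most $1/100$ to each site. Weights form a convex set $\cW$. We write $H(w)$ for the Shannon entropy and $|w-w'|$ for the total variation distance. A set $X$ \emph{$\gep$-splits} $w$ if $\gep<w(X)<1-\gep$.

Let $m=3n+1$. A \emph{random weight} is a function of $\go_1,\dots,\go_m$, and of extra variables independent of $\go$, which is defined on some event and takes values in $\cW$. Events involving a random weight always include the requirement that it is defined. A sampler can split a weight only if its index satisfies $0<s<2n$, and then it does not depend on $\go_m$. We may therefore encode $\go_m$ and the extra variables in $\go_m$ alone, when convenient.

We fix the parameters
\begin{gather*}
\gamma=10^{-4},\qquad J=\lceil\gamma^{-1}\log n\rceil,\qquad\lambda=2\log\log n,\qquad M=\lceil3n^\lambda\rceil,\\
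\theta=n^{-3},\qquad\alpha=M^{-6},\qquad\eta=\alpha^2,\qquad\rho=2\sqrt{\log(1/\eta)},
\end{gather*}
and, for $0\le j\le J$,
\[
\gep_j=\frac1{50}-\frac{j}{100J},\qquad r_j=3(J+j)\rho,\qquad\delta_j=\eta^{2j+2}.
\]
Note that $M$ exceeds every fixed power of $n$. By Lemma~\ref{lem:steer},
\begin{equation}\label{eq:disp}
\PP(\Delta>\rho)\le\eta\qquad\text{whenever }K\le1/\eta .
\end{equation}

\begin{definition}
A random weight $w$ is \emph{$j$-rigid} if it is defined with probability at least $\eta$ and
\begin{equation}\label{eq:rigid}
\PP\big(\|X\|\le r_j,\ X\ \gep_j\text{-splits }w\big)\le\delta_j\qquad\text{for every sampler }X.
\end{equation}
\end{definition}

\begin{pro}\label{pro:norigid}
For $n\ge n_0(d,\beta)$ there is no $J$-rigid weight.
\end{pro}

For the rest of the section we assume that a $J$-rigid weight exists. We reach a contradiction in three steps.
\begin{enumerate}[\bf i)]
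\item Rigid weights of almost maximal entropy are either almost equal or almost disjoint, and there are few of them.
\item Hence one of them can be followed continuously as the noise varies.
\item The translates of such a weight need more than one site per period.
\end{enumerate}

\subsection{Weights of maximal entropy}
Let $H_j$ be the supremum of the numbers $h$ such that some $j$-rigid weight has entropy at least $h$ wherever it is defined. Then $\log n\ge H_0\ge\dots\ge H_J\ge0$, so we can fix $j<J$ with $H_j-H_{j+1}\le\gamma$. Restricting a random weight to a smaller event preserves \eqref{eq:rigid}. Therefore
\begin{equation}\label{eq:max}
\PP\big(H(w)\ge H_j+\gamma\big)<\eta\qquad\text{for every $w$ satisfying \eqref{eq:rigid}.}
\end{equation}
Call a random weight $v$ \emph{extremal} if $H(v)\ge H_j-2\gamma$ wherever it is defined and, for every sampler $X$,
\[
\PP\big(\|X\|\le r_j,\ X\ \gep_{j+1}\text{-splits }v\big)\le\delta_j/M .
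\]

\begin{lem}\label{lem:ext}
Let $v_1,\dots,v_M$ be extremal, with any joint law of the extra variables. Then
\begin{enumerate}[\rm(a)]
\item $\PP(0.1<|v_1-v_2|<0.9)\le\eta$;
\item $\PP(|v_k-v_l|>0.1\text{ for all }k\ne l)\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
For a mixture $\bar v=\sum q_kv_k$, Pinsker's inequality gives
\begin{equation}\label{eq:conc}
H(\bar v)-\sum q_kH(v_k)\ge2\sum q_k|v_k-\bar v|^2 .
\end{equation}

(a) Define $w=(v_1+v_2)/2$ on the event in question. If a set $X$ $\gep_{j+1}$-splits neither $v_1$ nor $v_2$, then $v_1(X)$ and $v_2(X)$ are on the same side of $1/2$, since otherwise $|v_1-v_2|\ge0.96$. So $X$ does not $\gep_j$-split $w$, and $w$ satisfies \eqref{eq:rigid}. By \eqref{eq:conc}, $H(w)\ge H_j-2\gamma+0.005$. Now apply \eqref{eq:max}.

(b) On the event in question, let $\bar v_S$ be the average of the $v_k$, $k\in S$. Choose a nonempty $S\subset\{1,\dots,M\}$ which maximizes $\log|S|-\lambda H(\bar v_S)$, and set $w=\bar v_S$. Comparison with the full set gives $|S|\ge Mn^{-\lambda}\ge3$. At most one $v_k$ is within $0.05$ of $w$, so \eqref{eq:conc} gives $H(w)\ge H_j-2\gamma+0.003$. By \eqref{eq:max} it remains to check \eqref{eq:rigid}.

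Suppose that $X$ $\gep_{j+1}$-splits none of the $v_k$. Divide $S$ into $S_1$ and $S_2$ according to the side of $1/2$ on which $v_k(X)$ lies, with proportions $q\le1/2$ and $1-q$. If $q>0$, let $D=H(w)-qH(\bar v_{S_1})-(1-q)H(\bar v_{S_2})$. By \eqref{eq:conc}, $D\ge2q(1-q)(0.96)^2\ge0.9q$. Comparing $S$ with $S_1$ and with $S_2$, and averaging, we get
\[
\lambda D\le-q\log q-(1-q)\log(1-q)\le q\log(e/q).
\]
Hence $q\le e^{1-0.9\lambda}\le1/(100J)=\gep_j-\gep_{j+1}$, and $X$ does not $\gep_j$-split $w$. A union bound over $k$ gives \eqref{eq:rigid}.
\end{proof}

\subsection{A steady weight}
Let $u$ be uniform in $(0,1)^k$ and let $u^l$ be obtained from $u$ by resampling the $l$-th coordinate. We call $v:(0,1)^k\to\cW$ \emph{steady} if, for each $l$, almost surely
\[
\PP\big(|v(u)-v(u^l)|>0.2\ \big|\ u_1,\dots,u_l\big)\le\theta .
\]
Two steady weights cannot pass from being close to being far without visiting the intermediate distances.

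\begin{lem}\label{lem:01}
Let $v,v'$ be steady, $k\le m$, and $\PP(0.1<|v-v'|<0.9)\le\alpha$. Then
\[
\text{either}\quad\PP(|v-v'|>0.1)\le\alpha/\theta\quad\text{or}\quad\PP(|v-v'|<0.9)\le2\alpha/\theta .
\]
\end{lem}

\begin{proof}
Let $x_l$ and $b_l$ be the conditional probabilities, given $u_1,\dots,u_l$, of $\mathcal S=\{|v-v'|\le0.1\}$ and of $\{0.1<|v-v'|<0.9\}$. If resampling a coordinate moves both weights by at most $0.2$, their distance cannot jump between $[0,0.1]$ and $[0.9,1]$. Thus $|x_l-x_{l-1}|\le2\theta+b_l+b_{l-1}$. By Doob's inequality, all the $b_l$ are at most $\theta$ with probability at least $1-\alpha/\theta$. On that event $|1_{\mathcal S}-\PP(\mathcal S)|\le4m\theta<1/2$, so $1_{\mathcal S}$ is constant on it.
\end{proof}

\begin{pro}\label{pro:steady}
There is a steady $v:(0,1)^m\to\cW$ such that, for every sampler $X$,
\begin{equation}\label{eq:v}
\PP\big(\|X\|\le r_0,\ 0.02<v(X)<0.98\big)\le2\eta .
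\end{equation}
\end{pro}

\begin{proof}
Take a $(j+1)$-rigid weight with entropy at least $H_j-2\gamma$, written as a function of $\go_1,\dots,\go_m$. Compose it with the Knothe map of its domain, and restrict the result to the set $E$ where the displacement is at most $\rho$. By \eqref{eq:disp} and Lemma~\ref{lem:steer} we get $w:E\to\cW$ with $|E|\ge1/2$ and, for every sampler $X$,
\begin{equation}\label{eq:w}
\PP\big(\|X\|\le r_j+2\rho,\ X\ \gep_{j+1}\text{-splits }w\big)\le\delta_{j+1}/\eta=\eta\delta_j .
\end{equation}

A \emph{system of level $i$} assigns measurably to almost every $z\in(0,1)^i$ a possibly empty list of disjoint sets $A\subset(0,1)^{m-i}$, the \emph{sheets} over $z$, such that
\begin{enumerate}[(S1)]
\item $\{z\}\times A\subset E$ and $|A|\ge\alpha$;
\item the function $v_{z,A}(u)=w(z,T_Au)$ is steady;
\item $\int|v_{z,A}-v_{z,A'}|\,du>1/2$ for distinct sheets $A,A'$ over $z$.
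\end{enumerate}
Its mass is $\int\sum_A|A|\,dz$. At level $m$ we put one sheet, the one-point space, over each $z\in E$. This system has mass $|E|$. We show below that one can pass from level $i$ to level $i-1$ losing a mass of at most $3\theta$. As $3m\theta<1/2$, there is then a sheet $A$ at level $0$. The function $v=w\circ T_A$ is steady. By \eqref{eq:disp}, \eqref{eq:w} and Lemma~\ref{lem:steer}, the probability in \eqref{eq:v} is at most $\eta+\eta\delta_j/\alpha\le2\eta$.

So fix a system of level $i\ge1$. Write $z=(\go_1,\dots,\go_{i-1})$ and $u=(\go_{i+1},\dots,\go_m)$. A \emph{point} over $z$ is a pair $a=(y,A)$, where $y\in(0,1)$ and $A$ is a sheet over $(z,y)$. We put $v_a=v_{(z,y),A}$. The points carry the measure $\nu_z(dy,A)=|A|\,dy$, of total mass at most one. The sheets over $z$ will be classes of points whose functions $v_a$ almost coincide.

\smallskip\noindent\emph{Step 1: a random point gives an extremal weight.}
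Given $z$, use extra variables to draw $a=(y,A)$ from $\nu_z$, drawing nothing with the remaining probability. Consider the random weight $v_a(u)$, defined when $\Delta_A(u)\le\rho$.

Let $X$ be a sampler and condition on $\go_i=t$. Let $X^t$ be the sampler whose threshold at $i$ is $1_{t\le p_i}$, and whose later thresholds are those of $X$ computed with $t$ in place of $\go_i$. It reproduces the output of $X$, and its deviation is larger by at most $1$. Since $X^t$ ignores the $i$-th coordinate, we can let that coordinate carry $y$.

Fix $\ell\le1/\alpha$, and let $A_\ell$ be the $\ell$-th sheet over $(z,y)$. The map $(z,y,u)\mapsto(z,y,T_{A_\ell}u)$, extended by the identity where there is no such sheet, is a Knothe map. It sends $|A_\ell|\,dz\,dy\,du$ to the Lebesgue measure restricted to a subset of $E$. Apply Lemma~\ref{lem:steer} to $X^t$ and use \eqref{eq:w}. The probability that the $\ell$-th sheet is drawn, that $\|X\|\le r_j$ and that $X$ $\gep_{j+1}$-splits our weight is then at most $\eta\delta_j$. The sum over $\ell$ is at most $\alpha\delta_j\le\theta\delta_j/M$.

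Thus the weight is extremal, and it remains so if $a$ is drawn from any sub-probability measure bounded by $\nu_z/\theta$.

\smallskip\noindent\emph{Step 2: most pairs are close or far.}
Call a pair $a,a'$ of points over $z$ \emph{bad} if $\PP_u(0.1<|v_a-v_{a'}|<0.9)>\alpha$. Apply Lemma~\ref{lem:ext}(a) to two independent points. With \eqref{eq:disp} and Markov's inequality it gives
\begin{equation}\label{eq:bad}
\int(\nu_z\otimes\nu_z)(\text{bad pairs})\,dz\le3\eta/\alpha=3\alpha .
\end{equation}
By (S2), a pair which is not bad satisfies one of the alternatives of Lemma~\ref{lem:01}. We call it \emph{close} in the first case and \emph{far} in the second. A point $a$ is \emph{irregular} if the points forming a bad pair with it have mass at least $\sqrt\alpha$. By \eqref{eq:bad} the irregular points have average mass at most $3\sqrt\alpha$.

\smallskip\noindent\emph{Step 3: most points have many close points.}
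Let $\cN(a)$ be the set of points close to $a$. Call $a$ \emph{light} if $\nu_z(\cN(a))<\sqrt\alpha$, and let $\mathsf m(z)$ be the mass of the light points. When $\mathsf m(z)\ge\theta$, draw $M$ independent points from $\nu_z$ conditioned on being light. By Step 1 they give $M$ extremal weights. Distinguishing close, bad and far pairs, we see that two given ones are within $0.1$ of each other with probability at most
\[
\theta^{-2}\big(\sqrt\alpha+3\alpha+2\alpha/\theta\big)\le2\theta^{-2}M^{-3}.
\]
Lemma~\ref{lem:ext}(b) and \eqref{eq:disp} yield
\[
\PP(\mathsf m(z)\ge\theta)\le\eta+M\eta+2\theta^{-2}M^{-1}\le\theta .
\]
So the light points have average mass at most $2\theta$.

\smallskip\noindent\emph{Step 4: gluing.}
Discard the irregular and the light points. If $a$ and $a'$ remain, some $a''\in\cN(a)$ does not form a bad pair with $a'$. According to whether $a''$ is close to or far from $a'$,
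\begin{equation}\label{eq:alt}
\PP_u(|v_a-v_{a'}|>0.2)\le\theta\qquad\text{or}\qquad\PP_u(|v_a-v_{a'}|<0.8)\le\theta .
\end{equation}
The distance $\int|v_a-v_{a'}|\,du$ is less than $1/4$ in the first case and more than $3/4$ in the second. Hence the first case is an equivalence relation. Inequivalent points have disjoint sets $\cN(a)$, so there are at most $\alpha^{-1/2}$ classes. Discard those of mass less than $\alpha$. The total average loss is at most $2\theta+4\sqrt\alpha\le3\theta$.

By (S3) a class contains at most one point $(y,A(y))$ for each $y$. We declare $A^*=\bigcup_y\{y\}\times A(y)$ to be a sheet over $z$. These sets are disjoint and satisfy (S1). The Knothe map of $A^*$ has the form $(t,u)\mapsto(y(t),T_{A(y(t))}u)$, so that
\[
v_{z,A^*}(t,u)=v_{a(t)}(u),\qquad\text{with $a(t)$ in the class.}
\]
This function is steady in its first coordinate by the first case of \eqref{eq:alt}, and in the others by induction. The second case of \eqref{eq:alt} gives (S3).
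\end{proof}

\subsection{Proof of Proposition \ref{pro:norigid}}
Let $\tau$ be the shift of $\Z$ by $+1$, acting on sets, weights and noises. For a sampler or a random weight $Y$, define its translates by $Y_k(\go)=\tau^kY(\tau^{-k}\go)$. Translates of samplers are samplers, with the same law of cost and deviation. Hence the translates $v_k$ of the weight of Proposition~\ref{pro:steady} also satisfy \eqref{eq:v}.

We first build a cheap sampler which contains $v$, while none of its left translates does.

\begin{lem}\label{lem:private}
There is a sampler $Y$ with $\EE\cost(Y)\le C\log n$ such that $v(Y_{-k})=0$ for $k\ge2n$, and such that the event
\[
G=\{v(Y)\ge0.98\ \text{ and }\ v(Y_{-k})\le0.02\text{ for all }k\ge1\}
\]
has probability $1-O(1/n)$.
\end{lem}

\begin{proof}
Let $X^*$ be the exact sampler of index $n$. Then $v_{-n}(X^*)=1$, and $v_k(X^*)=0$ for $k\ge n$. So the largest $k$ with $v_k(X^*)>1/2$ takes some value $k_0\in[-n,n)$ on an event of probability at least $1/(2n)$. This event depends on the coordinates in $I=(-n,4n]$. Let $T$ be the Knothe map of the uniform law on it, and $\Delta$ its displacement. By Lemma~\ref{lem:steer}, $X(\go)=X^*(T\go)$ is the output of a sampler with $\|X\|\le\Delta$, and $\EE\Delta^2\le\log(2n)$. Thus $\EE\cost(X)\le C\log n$.

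By construction, $X(\go)$ has mass more than $1/2$ under $v_{k_0}(T\go)$, and at most $1/2$ under $v_k(T\go)$ for $k>k_0$. We now replace $T\go$ by $\go$ in these weights, one coordinate at a time. Let $T^l\go$ agree with $T\go$ up to the coordinate $l$ and with $\go$ afterwards. Then $T^l$ is the Knothe map of a law with density at most $2n$, and its displacement is at most $\Delta$. By Lemma~\ref{lem:steer}, \eqref{eq:v} and \eqref{eq:disp},
\[
\PP\big(X(\go)\ 0.02\text{-splits }v_k(T^l\go)\big)\le\PP(2\Delta>r_0)+4n\eta\le5n\eta .
\]
The noises $T^l\go$ and $T^{l-1}\go$ differ only at $l$. Given $\go_{\le l}$, their later coordinates are independent and uniform. Compare both with the noise in which the coordinate $l$ is resampled. Steadiness gives
\[
\PP\big(|v_k(T^l\go)-v_k(T^{l-1}\go)|>0.4\big)\le2\theta .
\]
Fix $k$. Outside an event of probability $O(n^{-2})$, the mass of $X(\go)$ under $v_k(T^l\go)$ stays in $[0,0.02]\cup[0.98,1]$ as $l$ varies, and moves by steps of at most $0.4$. It therefore stays in one of the two intervals. We conclude that each of the events $\{v_{k_0}(X)<0.98\}$ and $\{v_k(X)>0.02\}$, $k>k_0$, has probability $O(n^{-2})$. Moreover $v_k(X)=0$ for $k\ge n$.

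Take $Y=X_{-k_0}$, and note that $v(Y_{-k})$ has the law of $v_{k_0+k}(X)$.
\end{proof}

We now split $v$ with a random union of these translates. For $0<q\le1$, select each integer $k\ge0$ with probability $q$, independently of each other and of $\go$. Let $\Xi^q$ be the join of the $Y_{-k}$ over the selected $k\ge1$, and let $\Xi_+^q$ be the join over the selected $k\ge0$. Given the selection these are samplers, since only finitely many terms matter.

The random sampler $\Xi^q_+$ has the law of the translate of $\Xi^q$ by one site. Their mean costs are finite by Lemma~\ref{lem:cost}(c), and thus
\[
0=\EE\cost(\Xi_+^q)-\EE\cost(\Xi^q)=q\big(\EE\cost(Y\vee\Xi^q)-\EE\cost(\Xi^q)\big).
\]
Parts (a) and (c) of Lemma~\ref{lem:cost} give
\[
2\EE\|Y\wedge\Xi^q\|^2\le\EE\cost(Y\wedge\Xi^q)\le\EE\cost(Y)\le C\log n .
\]
On $G$ we have $v(\Xi^q)-0.02\le v(Y\wedge\Xi^q)\le v(\Xi^q)$. By \eqref{eq:v} and Markov's inequality, for every $q$,
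\begin{equation}\label{eq:nomid}
\PP\big(G,\ 0.04<v(\Xi^q)<0.98\big)\le2\eta+Cr_0^{-2}\log n\le(\log n)^{-2}.
\end{equation}

On the other hand, the shift moves a volume of exactly one site:
\[
\EE|Y\setminus\Xi^1|=\EE|\Xi_+^1\setminus\Xi^1|=\sum_{i\in\Z}\big(\PP(i-1\in\Xi^1)-\PP(i\in\Xi^1)\big)=1 .
\]
Each site has weight at most $1/100$, so $G'=G\cap\{v(\Xi^1)\ge0.9\}$ has probability at least $3/4$.

Fix $\go\in G'$ and let $\psi(q)=\EE[v(\Xi^q)\mid\go]$. Then $\psi(1)\ge0.9$, $\psi(2q)\le2\psi(q)$ and $\psi(q)\le2nq$. Hence $\psi(q)\in[1/3,2/3]$ for some $q=2^{-h}$ with $0\le h\le\log_2(6n)$. Removing one selected translate decreases $v(\Xi^q)$ by at most $0.02$, and these decreases add up to at most $1$. By the Efron--Stein inequality the conditional variance of $v(\Xi^q)$ is at most $0.02$. For this $q$, Chebyshev's inequality shows that $0.04<v(\Xi^q)<0.98$ with conditional probability at least $1/2$.

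The sum of the left side of \eqref{eq:nomid} over the $O(\log n)$ values of $h$ is therefore at least $3/8$. This contradicts \eqref{eq:nomid}. \qed

\section{Proof of Theorems \ref{thm:cyl} and \ref{thm:mix}}

\subsection{Proof of Theorem \ref{thm:cyl}}
We may take $s=n$. Let $\Gamma=(\log n)^3\log\log n$ and $k_*=\lceil100\log n\rceil$. Then
\[
r_J^2\le C\Gamma\qquad\text{and}\qquad k_*\log(1/\delta_J)\le C\Gamma .
\]
Let $X^1$ and $X^0$ be the samplers whose thresholds are the successive conditional probabilities of $\pi_n(\cdot\mid A)$ and of $\pi_n(\cdot\mid A^c)$. Their costs are at most $10\log n$. Put $Y_0=X^0\wedge X^1$. Depending on $\go$, choose $Y_0'\in\{X^0,X^1\}$ so that exactly one of $Y_0\subset Y_0'$ lies in $A$.

We shrink the gap between the two configurations in $k_*$ rounds. Suppose that exactly one of $Y_{k-1}\subset Y'_{k-1}$ lies in $A$, and that both are functions of $\go_1,\dots,\go_{3n}$. If $D=Y'_{k-1}\setminus Y_{k-1}$ has fewer than $100$ sites, we stop. Otherwise let $w$ be the uniform measure on $D$.

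By Proposition~\ref{pro:norigid}, on any event of probability at least $\eta$ on which $w$ is defined, and which depends only on $\go_1,\dots,\go_{3n}$, some sampler has deviation at most $r_J$ and $\frac1{100}$-splits $w$ with probability more than $\delta_J$. By freezing the coordinates $\go_i$, $i\le0$, we can take this sampler to depend only on $\go_1,\dots,\go_{3n}$. Repeat on the event where $w$ has not yet been split. We get a deterministic list of at most $1/\delta_J$ samplers such that, outside an event of probability $\eta$, some member $\xi_k$ of the list has $\|\xi_k\|\le r_J$ and $\frac1{100}$-splits $w$. On the exceptional event we stop.

Set $\Phi_{k-1}(X)=Y_{k-1}\vee(Y'_{k-1}\wedge X)$. The sampler $\Phi_{k-1}(\xi_k)$ has index $n$ and lies between $Y_{k-1}$ and $Y'_{k-1}$. It replaces the one which is on the same side of $A$, and this defines $Y_k\subset Y_k'$. The size of the gap has been multiplied by at most $0.99$. So, with probability at least $1-k_*\eta$, the final configuration $Y_k$ belongs to the set $A'$ of configurations which differ from an element of $\partial A$ at $100$ sites or fewer.

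It remains to bound its cost. By distributivity, $\Phi_k(X)$ equals either $\Phi_{k-1}(\xi_k\wedge X)$ or $\Phi_{k-1}(\xi_k\vee X)$. Thus $\Phi_{k-1}(\xi_k)$ arises from $\xi_k$ by successive joins or meets with $\xi_{k-1},\dots,\xi_1,Y_0',Y_0$, each used once. Call \emph{generators} the samplers $X^0,X^1,Y_0$ and the members of all the lists. Let $\cF$ be the deterministic family of samplers obtained from a generator by at most $k_*+1$ successive joins or meets with generators. Then $\log|\cF|\le C\Gamma$. By parts (b) and (c) of Lemma~\ref{lem:cost}, with probability at least $0.9$,
\[
-C\Gamma\le\cost(X)\le C_0\|X\|^2+C\Gamma\qquad\text{for all }X\in\cF .
\]
On this event, by Lemma~\ref{lem:cost}(a), each generator that was used has cost at most $C\Gamma$, and each operation increases the cost by at most $C\Gamma$.

With probability at least $1/2$, some $X\in\cF$ of index $n$ therefore satisfies $X\in A'$ and $\cost(X)\le C\Gamma\log n$. Lemma~\ref{lem:cost}(b) gives
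\[
\tfrac12\le|\cF|\,e^{C\Gamma\log n}\,\pi_n(A')\le|\cF|\,e^{C\Gamma\log n}\,(2n/\kappa)^{100}\,\pi_n(\partial A).
\]
Since $\Gamma\log n=o((\log n)^5)$, the theorem follows. \qed

\medskip
We use the theorem in the following form. Let $t_0=\exp(3(\log n)^5)$. For large $n$ and all $f:\Omega_s\to[0,1]$,
\begin{equation}\label{eq:wpi}
\pi_s\big(|P^s_{t_0}f-\pi_s(f)|\big)\le3n^{-10}.
\end{equation}
Indeed, apply Theorem~\ref{thm:cyl} to the level sets of $g=P^s_{t_0}f$. We get
\[
\pi_s(|g-\pi_s(g)|)\le2\int_0^1\pi_s(g>a)\,\pi_s(g\le a)\,da\le2n^{-10}+2e^{(\log n)^5}\sum_{i\in W_s}\pi_s(|\nabla_ig|).
\]
The last sum is at most $C\sqrt{n/t_0}$, because the Dirichlet form of $g$ is at most $1/t_0$ by the spectral theorem.

\subsection{Proof of Theorem \ref{thm:mix}}
From now on $f$ denotes an increasing function with values in $[0,1]$. Let $\Theta(N)$ be the smallest $t$ such that $P_t^\gL f(+)-P^\gL_tf(-)\le3/4$ for all $\gL\subset B_N$ and all such $f$. It is finite. Since $P_t^\gL f$ is increasing, iteration gives
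\begin{equation}\label{eq:iter}
P_t^\gL f(+)-P^\gL_tf(-)\le(3/4)^{\lfloor t/\Theta(N)\rfloor}.
\end{equation}
Fix a large $N$ and $\gL\subset B_N$. All error terms below are uniform in $\gL$ and $f$.

\smallskip\noindent\emph{Step 1: starting from plus.}
We localize to a logarithmic scale, as in \cite{GS}. Let $\ell=\lceil C\log N\rceil$ with $C$ large, and $t_1=\ell\,\Theta(\ell)$. For $x\in V\subset B_{2N}$ put $U=V\cap(x+B_\ell)$. Monotonicity, \eqref{eq:iter} and Lemma~\ref{lem:wsm} give, for $t\ge t_1$,
\[
P^V_t\gs_x(+)\le P^U_t\gs_x(+)\le\mu_U^+(\gs_x)+2(3/4)^\ell\le\mu^+_V(\gs_x)+N^{-4d}.
\]
Summing over $x$ in the monotone coupling, we get
\begin{equation}\label{eq:top}
P^V_tf\le\mu_V^+(f)+N^{-2d},\qquad\text{hence}\qquad\mu^+_V\big(|P_t^Vf-\mu^+_V(f)|\big)\le2N^{-2d}.
\end{equation}

\smallskip\noindent\emph{Step 2: starting from the plus phase.}
Let $f$ depend on the spins in $\gL$. Let $\gL\subset V\subset V'\subset B_{2N}$ with $V'\setminus V=\{y\}$. Setting the spin at $y$ to plus maps $\mu^+_{V'}$ to a measure bounded by $\mu^+_V/\kappa$, and does not change the spins in $\gL$. Since $P_t^\gL f\ge P_t^Vf$, \eqref{eq:top} gives
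\[
\mu^+_{V'}(P^\gL_{t_1}f)\ge\mu_V^+(f)-2N^{-2d}/\kappa .
\]
Iterate along a chain of domains from $B_{2N}$ to $\gL$. By Lemma~\ref{lem:wsm} the marginals of $\mu^+_{B_{2N}}$ and $\mu^+$ on $B_N$ are within $o(1)$ in total variation. With $t_2=|B_{2N}|\,t_1$, we obtain
\begin{equation}\label{eq:phase}
\mu^+(P^\gL_{t_2}f)\ge\mu^+_\gL(f)-o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: starting from minus.}
Take $R$, $n$ and $s^*$ from Lemma~\ref{lem:overlap}, and identify $\gL$ with $\varphi(\gL)$. For $s\le s^*$ no site of $\gL$ is frozen to plus under $\pi_s$. Thus $P_t^\gL f\ge P^s_tf$ by monotonicity.

Let $s<s^*$. Setting the spin at $s+1$ to plus maps $\pi_s$ to a measure bounded by $\pi_{s+1}/\kappa$, and does not change the spins in $\gL$. So \eqref{eq:wpi} gives
\[
\pi_s(P^\gL_{t_0}f)\ge\pi_{s+1}(f)-3n^{-10}/\kappa .
\]
Under $\pi_{s^*-n}$ all the spins in $\gL$ are minus. After $n$ iterations,
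\begin{equation}\label{eq:slide}
P^\gL_{nt_0}f(-)\ge\pi_{s^*}(f)-o(1).
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
Let $a=\mu_\gL^+(f)$ and $g=P^\gL_{t_2}f$. By \eqref{eq:top}, $g\le a+o(1)$ everywhere. With \eqref{eq:phase} this gives $\mu^+(|g-a|)=o(1)$. Lemma~\ref{lem:overlap} then yields $\pi_{s^*}(g)\ge a/2-o(1)$. Applying \eqref{eq:slide} to $g$, we find
\[
P^\gL_{nt_0+t_2}f(+)-P^\gL_{nt_0+t_2}f(-)\le a/2+o(1)\le3/4 .
\]
As $n=(40N)^{2d}$, there is $C_1$ such that, for all large $N$,
\[
\Theta(N)\le e^{C_1(\log N)^5}+N^{d+1}\Theta(\ell).
\]
For large $N$ we also have $\ell<N$ and $N^{d+1}e^{C_1(\log\ell)^5}\le\frac12e^{C_1(\log N)^5}$. Induction on $N$ gives
\begin{equation}\label{eq:Theta}
\Theta(N)\le Ce^{C_1(\log N)^5}.
\end{equation}

By \eqref{eq:iter} and the monotone coupling, the distance to equilibrium at time $t$ is at most $|\gL|(3/4)^{\lfloor t/\Theta(N)\rfloor}$ from any initial configuration. Hence $t^{\rm mix}_\gL\le C\Theta(N)\log N$ and $S_\gL\le C\Theta(N)$. Finally $L_\gL\le C|\gL|S_\gL$, because every configuration has probability at least $\kappa^{|\gL|}$ (see \cite{DS}). \qed

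\section{Relaxation of the plus phase}

We deduce Theorem~\ref{thm:auto} from the finite volume estimate, in the same way as in \cite{MT,LMST}.

\begin{proof}[Proof of Theorem \ref{thm:auto}]
The function $P_t\gs_0-m^*$ has mean zero under $\mu^+$, is bounded by $2$ in absolute value, and is maximal at the plus configuration. This gives the first inequality. By monotonicity, Lemma~\ref{lem:wsm} and \eqref{eq:iter},
\[
P_t\gs_0(+)-m^*\le P_t^{B_N}\gs_0(+)-m^*\le Ce^{-cN}+2(3/4)^{\lfloor t/\Theta(N)\rfloor}.
\]
Take $N=\lfloor\exp(c(\log t)^{1/5})\rfloor$. If $c$ is small, \eqref{eq:Theta} gives $\Theta(N)\le\sqrt t$ for large $t$, and the second inequality follows.
\end{proof}

\end{document}
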